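\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{mainthm}{Theorem}
\newtheorem*{WH}{Weyl--Horn Theorem}
\newtheorem*{DP}{Displacement Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\vd}{\vec d}
\newcommand{\Aut}{\operatorname{Aut}}
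\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}

\title[Springer fibers and singular values]{Springer fibers and singular values of conjugacy classes in semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Cartan projection of every conjugacy class in every real or complex semisimple Lie group. More generally, for any automorphism $\gamma$ of a semisimple group over a local field, we determine the set of vector-valued distances from $x$ to $\gamma x$, where $x$ runs over the symmetric space or the Bruhat--Tits building. This set is convex. It is cut out by finitely many linear inequalities, read off from the Schubert expansions of Springer fibers, and we identify which of them are strict. We deduce a linearization theorem for conjugacy classes, a converse to Mazur's inequality for arbitrary elements at maximal parahoric level, and an identification of the resulting polyhedra for Langlands dual groups.
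\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The relation between the eigenvalues and the singular values of a matrix is described by a classical result.

\begin{WH}[\cite{Wey49,Hor54}]
Let $z_1,\dots,z_n\in\C^\times$ and $\mu\in\R^n$. There is a complex matrix with eigenvalues $z_i$ and singular values $e^{\mu_i}$ if and only if $\mu$ majorizes $(\log|z_1|,\dots,\log|z_n|)$.
\end{WH}

Kostant \cite{Kos73} extended this to real semisimple Lie groups, by determining the hyperbolic parts of the elements of a Cartan double coset. Over a non-archimedean field $F$, the corresponding question is the non-emptiness of the generalized affine Springer fibers
\begin{equation}\label{eq:KV}
\{g\in G(F)/G(\mathcal O_F)\mid g^{-1}\gamma g\in G(\mathcal O_F)\,t^\mu\, G(\mathcal O_F)\}
\end{equation}
of Kottwitz and Viehmann \cite{KV12}. For regular semisimple $\gamma$ in a loop group, it is governed by the same majorization condition, called Mazur's inequality in this context; see \cite{KV12,Chi22}.

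In these results the conjugacy class is either regular or allowed to vary. Once a singular class is prescribed, majorization is far from sufficient. The general question is best posed geometrically. Let $X$ be the symmetric space or the Bruhat--Tits building of $G$, and let $\vd(x,y)$ be the distance with values in the Weyl chamber.

\begin{DP}
For an element, or more generally an automorphism, $\gamma$ of $G$, determine
\[
D(\gamma):=\{\vd(x,\gamma x)\mid x\in X\}.
\]
\end{DP}

For an element of a real or complex group, $D(\gamma)$ is the Cartan projection of its conjugacy class, that is, the set of logarithmic singular values of its conjugates.

The closest earlier work concerns two families of singular $\gamma$. If $\gamma$ permutes the factors of $G^n$ cyclically, then $D(\gamma)$ is the set of side lengths of $n$-gons. This case already contains Horn's problem on sums of Hermitian matrices. It was settled by Klyachko \cite{Kly98,Kly00} for $\GL_n(\C)$, and in general by Kapovich, Leeb and Millson \cite{KLM1,KLM2}; see also \cite{BS00,AMW01,EL05}. If $\gamma=t^\lambda$ is a translation in a split loop group, then the problem is a case of the problem of ideal triangles, which Haines, Kapovich and Millson \cite{HKM12} related to branching to Levi subgroups. For arbitrary $\gamma$ in a general group, we know of no earlier description of $D(\gamma)$, and no proof that it is convex. This paper solves the Displacement Problem for all $G$ and all $\gamma$.

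\subsection{Main results}
Let $F$ be $\R$, $\C$, or a complete discretely valued field with perfect residue field. We extend its absolute value to $\bar F$. Let $G$ be a semisimple $F$-group, which we may take to be adjoint, and let $\gamma\in\Aut(G)(F)$.

Fix a maximal $F$-split torus $T_0$. Choose a maximal torus and a Borel subgroup $T\subset B$ of $G_{\bar F}$, with $T\supset T_0$ and with $B$ inside a minimal parabolic $F$-subgroup. Put $\fa=X_*(T)\otimes\R$ and $\fa_F=X_*(T_0)\otimes\R$, and let $\fa^+$ be the closed dominant chamber. Then $\vd$ takes values in $\fa_F^+=\fa_F\cap\fa^+$. We identify $\fa$ with its dual by $(\lambda,\mu)=\sum_\alpha\alpha(\lambda)\alpha(\mu)$, the sum being over all roots. Let $W$ be the Weyl group of $T$, and $w_0$ its longest element.

Let $\sB=G_{\bar F}/B$ be the variety of Borel subgroups, and let $S_y$ be the closure of $ByB/B$. For a closed irreducible $Z\subset\sB$, we write in the Chow group
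\[
[Z]=\sum_{y\in W}c_y(Z)[S_y],\qquad \supp Z:=\{y\in W\mid c_y(Z)\neq0\}.
\]
The automorphism $\gamma$ induces a permutation $\theta$ of the simple roots. For a $\theta$-orbit $J$ and $B'\in\sB$, let $Q_J(B')\supset B'$ be the parabolic subgroup whose Levi factor has the simple roots outside $J$. Let $\fu_J(B')$ be the Lie algebra of its unipotent radical, and let $\rho_J\in\fa^+$ be the sum of the roots in $\fu_J(B)$. On the Springer fiber $\sB^\gamma=\{B'\mid\gamma B'=B'\}$, the function
\[
\ell_J(B'):=\log\big|\det\big(\gamma\mid\fu_J(B')\big)\big|
\]
is locally constant, since $\sB^\gamma$ is projective. Thus each closed irreducible $Z\subset\sB^\gamma$ and each $J$ give a system of inequalities
\begin{equation}\label{eq:main}
(w_0\mu,\;y\rho_J)\le\ell_J(Z)\qquad\text{for all }y\in\supp Z.
\end{equation}
We also need the subset
\[
\sB^\gamma_J:=\{B'\in\sB^\gamma\mid Q_J(B')\text{ has no $\gamma$-stable Levi subgroup}\}.
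\]
It is closed. Indeed, a $\gamma$-stable parabolic subgroup has a $\gamma$-stable Levi subgroup exactly when it has a $\gamma$-stable opposite, and opposition is an open condition.

\begin{definition}
Let $\Delta(\gamma)$ be the set of $\mu\in\fa^+$ satisfying \eqref{eq:main} for all $J$ and all irreducible components $Z$ of $\sB^\gamma$. Let $\Delta^\circ(\gamma)$ be the set of $\mu\in\Delta(\gamma)$ that also satisfy \eqref{eq:main} \emph{strictly} for all $J$ and all irreducible components $Z$ of $\sB^\gamma_J$.
\end{definition}

\begin{mainthm}[Section \ref{s:proof}]\label{thm:A}
If $F$ is non-archimedean, then
\[
D(\gamma)=\Delta(\gamma)\cap\fa_F.
\]
If $F=\R$ or $\C$, then
\[
D(\gamma)=\Delta^\circ(\gamma)\cap\fa_F,\qquad \overline{D(\gamma)}=\Delta(\gamma)\cap\fa_F.
\]
\end{mainthm}

Here $G$ need not be quasi-split, $\gamma$ need not be semisimple or tame, and the characteristic is arbitrary. Every isometry of a symmetric space of noncompact type comes from an automorphism of the corresponding adjoint real group, so we obtain the following.

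\begin{corollary}
The vector-valued displacements of any isometry of a symmetric space of noncompact type form a convex set with polyhedral closure. For every $F$, the set $D(\gamma)$ depends only on the $G(\bar F)$-conjugacy class of $\gamma$. If $\gamma\in G(\R)$ has a complex conjugate with Cartan projection $\mu\in\fa_\R^+$, then it has a real conjugate with Cartan projection $\mu$.
\end{corollary}

For the cyclic permutation of $G^n$, the Springer fiber is the diagonal. The numbers $c_y$ are then the structure constants of Schubert calculus, and \eqref{eq:main} becomes the generalized triangle inequalities. For an outer automorphism of $\operatorname{PGL}_n(\C)$, the theorem gives the singular values, up to a common scalar, of the matrices $gAg^{\top}$ congruent to a given invertible $A$.

Our second result compares conjugacy classes with adjoint orbits. It is the analogue of Thompson's conjecture on products of matrices, which was proved in \cite{Kly00,AMW01,EL05,KLM1}. Let $F=\R$ or $\C$, and fix a Cartan decomposition $\fg(F)=\mathfrak k\oplus\fp$ with $\fa_F\subset\fp$. For $Y\in\fg(F)$, let $L(Y)$ be the set of elements of $\fa_F^+$ that occur as the $\fp$-component of a $G(F)$-conjugate of $Y$.

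\begin{mainthm}[Section \ref{s:linear}]\label{thm:B}
If $\ad Y$ has no nonzero eigenvalue in $2\pi i\Z$, then
\[
D(\exp Y)=L(Y).
\]
\end{mainthm}

We next return to \eqref{eq:KV}. Let $F$ be non-archimedean with uniformizer $\varpi$, normalized by $\log|\varpi|=-1$, and let $G$ be split. For $\mu\in X_*(T)$, put $t^\mu=\mu(\varpi^{-1})$. Let $\kappa:G(F)\to\pi_1(G)$ be the Kottwitz homomorphism. Let $k_G$ be the least common multiple of the coefficients of the highest roots of $G$.

\begin{mainthm}[Section \ref{s:KV}]\label{thm:C}
Let $\gamma\in G(F)$ be arbitrary, and let $\mu\in X_*(T)$ be dominant with $\kappa(t^\mu)=\kappa(\gamma)$. The following conditions are equivalent.
\begin{enumerate}
\item $\mu\in\Delta(\gamma)$.
\item The $G(F)$-conjugacy class of $\gamma$ meets $t^\mu K_v$, where $K_v$ is the parahoric subgroup of some vertex $v$ of the standard apartment.
\item For every finite extension $E/F$ whose ramification index is divisible by $k_G$, the $G(E)$-conjugacy class of $\gamma$ meets $G(\mathcal O_E)t^\mu G(\mathcal O_E)$.
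\item The conclusion of (3) holds for some finite extension $E/F$.
\end{enumerate}
\end{mainthm}

The vertex in (2) cannot always be taken to be hyperspecial (Remark \ref{r:hyperspecial}), so Theorem \ref{thm:C} decides the non-emptiness of \eqref{eq:KV} only after a bounded ramified extension.

Finally, suppose that $F$ has characteristic zero and $\gamma\in G(F)$. In Section \ref{s:dual}, we attach to $\gamma$ its Newton point $\nu(\gamma)\in\fa^+$ and, by the Springer correspondence, an irreducible representation $\sigma(\gamma)$ of the stabilizer of $\nu(\gamma)$ in $W$.

\begin{mainthm}[Theorem \ref{thm:weyl}]\label{thm:D}
The polyhedron $\Delta(\gamma)$ depends only on the reflection group $(W,\fa)$ with its chamber, and on the pair $(\nu(\gamma),\sigma(\gamma))$. In particular, if elements of Langlands dual complex groups have the same pair, then the Cartan projections of their conjugacy classes have the same closure.
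\end{mainthm}

\begin{example}[Section \ref{s:example}]\label{ex:intro}
Let $c>0$ and $\gamma=\diag(e^c,e^{-c})\oplus\gamma_0\in\Sp_6(\C)$, with $\gamma_0\in\Sp_4(\C)$. Write singular values as $e^{\pm\mu_i}$ with $\mu_1\ge\mu_2\ge\mu_3\ge0$. Majorization says only that $\mu_1\ge c$. In fact,
\[
\Delta(\gamma)=
\begin{cases}
\{\mu_1-\mu_3\ge c\}&\text{if $\gamma_0$ is a transvection},\\
\{\mu_1-\mu_2+\mu_3\ge c\}&\text{if $\gamma_0=I_2\oplus(-I_2)$}.
\end{cases}
\]
The first polyhedron is also that of the semisimple element $\diag(e^c,e^{-c})\oplus I_1\oplus(-I_4)$ of the dual group $\SO_7(\C)$. In the second case, $\mu=(c,c,0)$ is attained in the $\GL_6(\C)$-class of $\gamma$ but not in its symplectic class. So the answer for $G$ is not the restriction of the answer for $\GL_n$.
\end{example}

\subsection{Idea of proof}

\subsubsection{A fixed point problem}
A vector $\xi$ in the cone over $\partial X$ defines a non-expanding map $x\mapsto x+\xi$. We have $\mu\in D(\gamma)$ if and only if the equation
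\begin{equation}\label{eq:fixed}
\gamma x=x+\xi
\end{equation}
has a solution for some $\xi$ of type $\mu$. Every point at infinity fixed by $\gamma$ gives an inequality that obstructs \eqref{eq:fixed}. In a building these inequalities suffice. In a symmetric space approximate solutions may escape to infinity, and this is controlled by the fixed points that have no fixed opposite.

The reduction to a fixed point problem is due to Kapovich--Leeb--Millson \cite{KLM1,KLM2} in the case of polygons; see also Balser \cite{Bal06}. For isocrystals, \eqref{eq:fixed} defines the strongly divisible lattices of Laffaille \cite{Laf80}. Cornut \cite{Cor16,Cor15} proved the corresponding fixed point criterion in buildings and applied it to Mazur's inequality for $G$-isocrystals.

\subsubsection{General position}
For one sufficiently general Borel subgroup, the obstructions are as weak as possible for all $\mu$ at once. This gives convexity, and Kleiman's transversality theorem turns the obstructions into \eqref{eq:main}. General flags are used in this way in \cite{Kly98,BS00,FR05,KLM1}. We prove necessity over extensions of $F$ and sufficiency over $F$ itself. As a result, only the geometry of $\sB^\gamma$ over $\bar F$ enters the answer.

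\subsection{Plan of the paper}
Section \ref{s:cat0} contains the metric arguments. In Section \ref{s:exact}, we characterize $D(\gamma)$ in terms of admissible vectors at infinity. Section \ref{s:springer} translates this into Schubert calculus and proves Theorem \ref{thm:A}. Theorems \ref{thm:B}, \ref{thm:C} and \ref{thm:D} are proved in Sections \ref{s:linear}, \ref{s:KV} and \ref{s:dual}.

\section{Admissible vectors at infinity}\label{s:cat0}

Throughout this section, $X$ is either a Bruhat--Tits building as above, or the product of a symmetric space of noncompact type with a Euclidean space. In the second case, an \emph{apartment} is a maximal flat. Then $X$ is a complete CAT(0) space. Any two points of $X$ lie in an apartment, and any two points of $\partial X$ lie in the boundary of an apartment. For background, see \cite{BH99,Ebe96,Cor20}.

\subsection{Busemann functions}
Let $\sC(X)$ be the cone over $\partial X$. We call its elements \emph{vectors}; a nonzero vector $\xi$ has a length $|\xi|$ and a direction in $\partial X$. Put
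\[
\langle\xi,\eta\rangle=|\xi|\,|\eta|\cos\angle(\xi,\eta),
\]
where $\angle$ is the Tits angle. Let $x+\xi$ be the point at distance $|\xi|$ from $x$ on the ray towards $\xi$. The distance between asymptotic rays is non-increasing, so the map $x\mapsto x+\xi$ is $1$-Lipschitz. In a symmetric space, $\xi_x\in T_xX$ denotes the initial velocity of $t\mapsto x+t\xi$.

For $\eta\ne0$, let $\beta_\eta$ be a Busemann function of the direction of $\eta$, and put
\[
b_\eta(x,y)=|\eta|\,\big(\beta_\eta(x)-\beta_\eta(y)\big),\qquad b_0=0.
\]
This function is concave and Lipschitz in $y$. In a symmetric space, its gradient at $y$ is $\eta_y$.

\begin{lemma}\label{l:busemann}
For $t\ge0$, let $f(t)=b_\eta(x,x+t\xi)-t\langle\xi,\eta\rangle$.
\begin{enumerate}
\item The function $f$ is concave and non-decreasing, with $f(0)=0$. It vanishes if $x$ lies in an apartment whose cone contains $\xi$ and $\eta$.
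\item Let $X$ be a symmetric space. Then $(\xi_x,\eta_x)\ge\langle\xi,\eta\rangle$. If equality holds, in particular if $f(1)=0$, then $\xi_x$ and $\eta_x$ are tangent to a common apartment.
\end{enumerate}
\end{lemma}

\begin{proof}
On an apartment $A$ whose cone contains $\xi$ and $\eta$, we have $b_\eta(a,a')=(a'-a,\eta)$. So $f=0$ for $x\in A$. For any $x$, the ray $x+t\xi$ stays at bounded distance from $a+t\xi$. Hence $f$ is bounded, and a bounded concave function on $[0,\infty)$ is non-decreasing.

In (2), we have $f'(0)=(\xi_x,\eta_x)-\langle\xi,\eta\rangle$. Suppose that this vanishes and that $\xi_x,\eta_x$ are not proportional. Then the angle at $x$ equals the Tits angle, so the two rays span a flat sector \cite[II.9.9]{BH99}. A tangent plane of curvature zero in a symmetric space is tangent to a maximal flat.
\end{proof}

Let $\gamma$ be an isometry of $X$. If $\gamma\eta=\eta$, then
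\[
\tau_\gamma(\eta):=b_\eta(x,\gamma x)
\]
does not depend on $x$, and $\gamma\mapsto\tau_\gamma(\eta)$ is a homomorphism on the stabilizer of $\eta$.

\begin{definition}
A vector $\xi$ is \emph{admissible} for $\gamma$ if $\langle\xi,\eta\rangle\le\tau_\gamma(\eta)$ for every $\gamma$-fixed vector $\eta$. A $\gamma$-fixed vector $\eta$ is \emph{tight} for $\xi$ if equality holds. We call $\xi$ \emph{stable} if it is admissible and $0$ is its only tight vector.
\end{definition}

\subsection{A fixed point criterion}
The following is a form of the horofunction theorem for non-expanding maps; compare Gaubert--Vigeral \cite{GV12} and Cornut \cite{Cor16}. We give a direct proof, which allows $X$ not to be locally compact.

\begin{proposition}\label{p:fixed}
Let $\gamma$ be an isometry of $X$, and let $\xi\in\sC(X)$.
\begin{enumerate}
\item If \eqref{eq:fixed} has a solution, then $\xi$ is admissible.
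\item If $\xi$ is admissible, then $\inf_xd(\gamma x,x+\xi)=0$.
\item If $\xi$ is stable and $X$ is locally compact, then \eqref{eq:fixed} has a solution.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is the inequality $f(1)\ge0$ of Lemma \ref{l:busemann}.

For the other parts, consider the $1$-Lipschitz map $\Phi(x)=\gamma^{-1}(x+\xi)$, and put $\delta=\inf_xd(x,\Phi x)$. Assume either that $\delta>0$, or that $X$ is locally compact and $\Phi$ has no fixed point. It suffices to find a $\gamma$-fixed unit vector $\eta$ with
\begin{equation}\label{eq:destab}
\langle\xi,\eta\rangle\ge\tau_\gamma(\eta)+\delta.
\end{equation}

\textbf{Step 1.} Fix $o\in X$. For $0<s<1$, send $y$ to the point of $[o,\Phi y]$ at distance $s\,d(o,\Phi y)$ from $o$. This map is $s$-Lipschitz, so it has a fixed point $y_s$. Put $r_s=d(o,y_s)$ and $\delta_s=d(y_s,\Phi y_s)$. Then
\[
d(o,\Phi y_s)=r_s+\delta_s,\qquad \delta_s=\tfrac{1-s}{s}\,r_s,\qquad \delta\le\delta_s\le d(o,\Phi o).
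\]
The last inequality holds because $d(\Phi o,\Phi y_s)\le r_s$.

We claim that $r_s\to\infty$ as $s\to1$. Otherwise $\delta_s\to0$ along a bounded sequence of points $y_s$. Then $\delta=0$, so $X$ is locally compact, and a limit point of the sequence is fixed by $\Phi$. This contradicts our assumption.

\textbf{Step 2.} We find $s_n\to1$ such that $y_n:=y_{s_n}$ converges to a point $\eta\in\partial X$. This is clear if $X$ is locally compact. Otherwise $\delta>0$, and we choose $s_n$ so that $\delta_n:=\delta_{s_n}$ has a limit, which is positive. Write $r_n=r_{s_n}$.

Let $\varphi$ be the comparison angle at $o$ of the triangle $(o,y_m,y_n)$. Since $y_n\in[o,\Phi y_n]$ for all $n$, the comparison angle at $o$ of $(o,\Phi y_m,\Phi y_n)$ is at least $\varphi$. Hence $d(\Phi y_m,\Phi y_n)\le d(y_m,y_n)$ gives
\[
(r_m+\delta_m)^2+(r_n+\delta_n)^2-2(r_m+\delta_m)(r_n+\delta_n)\cos\varphi\le r_m^2+r_n^2-2r_mr_n\cos\varphi.
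\]
It follows that
\[
\cos\varphi\ \ge\ \frac{r_m\delta_m+r_n\delta_n+\frac12(\delta_m^2+\delta_n^2)}{r_m\delta_n+r_n\delta_m+\delta_m\delta_n}\ \ge\ \min\Big(\frac{\delta_m}{\delta_n},\frac{\delta_n}{\delta_m}\Big).
\]
Thus $\varphi\to0$ as $m,n\to\infty$. For every $R$, the points of $[o,y_n]$ at distance $R$ from $o$ therefore form a Cauchy sequence. So the segments $[o,y_n]$ converge to a ray.

\textbf{Step 3.} The points $\Phi y_n$ and $\gamma\Phi y_n=y_n+\xi$ are at bounded distance from $y_n$. Both sequences thus converge to $\eta$, and $\gamma\eta=\eta$. For every $y\in X$,
\[
d(\Phi y,\Phi y_n)-d(o,\Phi y_n)\le d(y,y_n)-d(o,y_n)-\delta.
\]
Normalized distance functions converge to the Busemann function \cite[II.8.13]{BH99}, so
\[
\delta\le b_\eta(y,\Phi y)=b_\eta(y,y+\xi)-\tau_\gamma(\eta).
\]
Taking $y$ in an apartment whose cone contains $\xi$ and $\eta$ gives \eqref{eq:destab}.
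\end{proof}

\section{From admissible vectors to displacements}\label{s:exact}

Now let $X=X_F$ be the symmetric space or building of $G$ over $F$, with the metric given by $(\ ,\ )$, and let $\gamma\in\Aut(G)(F)$. The cone of the standard apartment is $\fa_F$. Every $\xi\in\sC(X)$ has the form $g\mu$, with $g\in G(F)$ and a unique $\mu\in\fa_F^+$, the \emph{type} of $\xi$. We have $\vd(x,x+\xi)=\mu$. Let $P_\mu\supset B$ be the parabolic subgroup with the roots $\alpha$ such that $\alpha(\mu)\ge0$, and put $P_\xi=gP_\mu g^{-1}$. The stabilizer of $\xi$ in $G(F)$ is $P_\xi(F)$.

Since every segment extends to a ray, $D(\gamma)$ is the set of types of the vectors $\xi$ for which \eqref{eq:fixed} has a solution.

\subsection{Buildings}

\begin{proposition}\label{p:building}
If $F$ is non-archimedean, then $D(\gamma)$ is the set of types of admissible vectors.
\end{proposition}

\begin{proof}
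The vector-valued distance satisfies $|\vd(x,y)-\vd(x,z)|\le d(y,z)$. By Proposition \ref{p:fixed}, the set of types of admissible vectors therefore lies between $D(\gamma)$ and its closure. It remains to show that $D(\gamma)$ is closed.

Fix a closed alcove $\mathbf c$ in the standard apartment $A$. For every closed alcove $\mathbf c'$ of $X$, there is $g\in G(F)$ with $g\mathbf c'=\mathbf c$ and $g\gamma\mathbf c'\subset A$. Then $\psi=g\gamma g^{-1}|_{\mathbf c}$ is an isometry from $\mathbf c$ onto a closed alcove of $A$, and
\[
\{\vd(x,\gamma x)\mid x\in\mathbf c'\}=\{\vd(z,\psi z)\mid z\in\mathbf c\}.
\]
For each $R$, only finitely many isometries from $\mathbf c$ onto alcoves of $A$ move some point by at most $R$. Hence $D(\gamma)$ is a locally finite union of compact sets.
\end{proof}

\subsection{Symmetric spaces}\label{s:symmetric}
Let $F=\R$ or $\C$. We recall the algebraic description of $\sC(X)$; see \cite[Chapter 2]{Ebe96}. An element $h\in\fg(F)$ is \emph{hyperbolic} if $\ad h$ is diagonalizable with real eigenvalues. Equivalently, $h=\Ad(g)\mu$ with $g\in G(F)$ and $\mu\in\fa_F^+$. We then say that $h$ \emph{represents} the vector $\eta=g\mu$.

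The non-negative eigenspaces of $\ad h$ span $\Lie P_\eta$. The positive ones span the Lie algebra $\fu_\eta$ of the unipotent radical $U_\eta$ of $P_\eta$. The representatives of $\eta$ form the set
\begin{equation}\label{eq:reps}
\Ad(U_\eta(F))\,h=h+\fu_\eta(F).
\end{equation}
Taking centralizers identifies this set with the set of Levi $F$-subgroups of $P_\eta$, as both are torsors under $U_\eta(F)$. Thus a $\gamma$-fixed vector $\eta$ has a $\gamma$-fixed representative if and only if $P_\eta$ has a $\gamma$-stable Levi $F$-subgroup.

Let $M$ be the centralizer of $h$, and let $X_M\subset X$ be the set of points whose Cartan involution sends $h$ to $-h$. This is a totally geodesic subspace, namely the symmetric space of $M(F)$. Its cone consists of the vectors having a representative in $\fm(F)$. Its de Rham decomposition gives
\[
X_M=X_0\times V,\qquad \sC(X_M)=\sC(X_0)\times V.
\]
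Here $X_0$ is of noncompact type or a point, and $V$ is the Euclidean space of hyperbolic elements in the center of $\fm(F)$. If $\gamma h=h$, then $\gamma$ preserves $X_M$ and acts on each of the two factors.

\begin{definition}
An admissible vector is \emph{strongly admissible} if each of its tight vectors has a $\gamma$-fixed representative.
\end{definition}

The next lemma plays the role of a Jordan--H\"older filtration.

\begin{lemma}\label{l:JH}
Let $\xi$ be strongly admissible. Then there are a $\gamma$-fixed hyperbolic element $h$, with centralizer $M$, and a vector $\xi'=(\xi_0,\xi_1)\in\sC(X_0)\times V$ of the same type as $\xi$, such that $\xi_0$ is stable in $X_0$ and $\xi_1$ is admissible in $V$.
\end{lemma}

\begin{proof}
Among the tight vectors for $\xi$, including $0$, choose $\eta$ with $P_\eta$ of minimal dimension. Let $h$ be a $\gamma$-fixed representative of $\eta$, so that $\eta\in V$. Since $\xi$ and $\eta$ lie in the cone of one apartment, they have commuting representatives. By \eqref{eq:reps}, there is then $u\in U_\eta(F)$ with $\xi':=u\xi\in\sC(X_M)$. As $u$ fixes $\eta$, we have
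\[
\langle\xi',\eta\rangle=\langle\xi,\eta\rangle=\tau_\gamma(\eta).
\]

Let $\zeta\in\sC(X_M)$ be $\gamma$-fixed, with representative $z\in\fm(F)$. For $N>0$, the vector $\zeta_N=\zeta+N\eta\in\sC(X_0)\times V$ is $\gamma$-fixed and is represented by $z+Nh$. Take $N$ large. Then
\[
U_\eta\subset P_{\zeta_N}\subset P_\eta,
\]
and $P_{\zeta_N}=P_\eta$ only if $z$ is central in $\fm$, that is, only if $\zeta\in V$. In particular, $u$ fixes $\zeta_N$. By the product structure of $X_M$, we have $b_{\zeta_N}=b_\zeta+Nb_\eta$ on $X_M$, and $\langle\xi',\zeta_N\rangle=\langle\xi',\zeta\rangle+N\langle\xi',\eta\rangle$. Therefore
\[
\tau_\gamma(\zeta)-\langle\xi',\zeta\rangle=\tau_\gamma(\zeta_N)-\langle\xi',\zeta_N\rangle=\tau_\gamma(\zeta_N)-\langle\xi,\zeta_N\rangle\ge0.
\]
If equality holds, then $\zeta_N$ is tight for $\xi$, and $\zeta\in V$ by the choice of $\eta$. Taking $\zeta\in\sC(X_0)$ and $\zeta\in V$ proves the two assertions.
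\end{proof}

\begin{proposition}\label{p:symmetric}
If $F=\R$ or $\C$, then $D(\gamma)$ is the set of types of strongly admissible vectors.
\end{proposition}

\begin{proof}
Suppose that $\gamma x=x+\xi$. Then $\xi$ is admissible by Proposition \ref{p:fixed}(1). Let $\eta\ne0$ be tight, so that $b_\eta(x,x+\xi)=\langle\xi,\eta\rangle$. By Lemma \ref{l:busemann}(2), the points $x$ and $\gamma x$ lie in an apartment whose cone contains $\eta$. The geodesic lines through $x$ and $\gamma x$ towards $\eta$ are therefore parallel. Since $\gamma$ maps the first line to the second, it fixes their other endpoint $\eta^-$. So $P_\eta\cap P_{\eta^-}$ is a $\gamma$-stable Levi $F$-subgroup of $P_\eta$, and $\xi$ is strongly admissible.

Conversely, let $\xi$ be strongly admissible, and take $\xi'=(\xi_0,\xi_1)$ as in Lemma \ref{l:JH}. By Proposition \ref{p:fixed}(3), there is $x_0\in X_0$ with $\gamma x_0=x_0+\xi_0$. By Proposition \ref{p:fixed}(2), the affine map $x_1\mapsto\gamma x_1-x_1-\xi_1$ on $V$ takes arbitrarily small values. Its image is closed, so it has a zero $x_1$. Then $x=(x_0,x_1)$ satisfies $\gamma x=x+\xi'$.
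\end{proof}

\section{Springer fibers and the displacement polyhedron}\label{s:springer}

\subsection{Extension of the base field}\label{s:basechange}
Fix a finite Galois extension $E_0/F$ over which $T$ and $B$ are defined and $T$ is split; in the archimedean case take $E_0=\C$. In this section, $E$ ranges over the finite extensions of $E_0$.

There is an $\Aut(G)(F)$-equivariant isometric embedding $X_F\subset X_E$. It maps apartments affinely into apartments, and it induces $g\mu\mapsto g\mu$ on cones. For symmetric spaces, this is complexification. For buildings and $E=E_0$, it is the canonical embedding of \cite[2.6]{Tit79} and \cite{Rou77}. For the split group $G_{E_0}$, the further embedding into $X_E$ comes from a Chevalley basis. These embeddings preserve $\vd$, $x+\xi$, $\langle\ ,\ \rangle$ and $\tau_\gamma$.

For $\lambda\in\fa^+$ and $B'=gBg^{-1}$ with $g\in G(E)$, put
\[
\lambda_{B'}:=g\lambda\in\sC(X_E).
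\]
By enlarging $E$, we can use this notation for every $B'\in\sB(\bar F)$. We have $\gamma(\lambda_{B'})=(\theta\lambda)_{\gamma B'}$. We say that $(B',B'')$ has \emph{position} $w$ if it is conjugate to $(B,wBw^{-1})$. In that case
\begin{equation}\label{eq:position}
\langle\mu_{B'},\lambda_{B''}\rangle=(\mu,w\lambda).
\end{equation}

\begin{lemma}\label{l:tau}
The $\gamma$-fixed vectors in $\bigcup_E\sC(X_E)$ are the vectors $\lambda_{B''}$ with $B''\in\sB^\gamma$ and $\lambda=\sum_Jc_J\rho_J$, where $c_J\ge0$. For such a vector,
\[
\tau_\gamma(\lambda_{B''})=\sum_Jc_J\,\ell_J(B'').
\]
\end{lemma}

\begin{proof}
The vector $\rho_J$ is $\theta$-invariant, orthogonal to the simple roots outside $J$, and positive on those in $J$. So the $\rho_J$ generate the cone of $\theta$-invariant elements of $\fa^+$. If $\gamma\eta=\eta$, then the type of $\eta$ is $\theta$-invariant and $\gamma$ preserves $P_\eta$. Every automorphism of a linear algebraic group over $\bar F$ preserves a Borel subgroup \cite[7.2]{Ste68}. Applying this to $P_\eta$ proves the first assertion.

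For the formula, let $T''\subset B''$ be a split maximal $E$-torus with apartment $A''$, and let $U''$ be the unipotent radical of $B''$. By the Iwasawa decomposition, $X_E=U''(E)A''$, and
\[
b_{\lambda_{B''}}(ua,u'a')=(\lambda_{B''},\,a'-a)\qquad(u,u'\in U''(E),\ a,a'\in A'').
\]
This is linear in $\lambda$, so we may assume that $\lambda=\rho_J$. An element $t\in T''(E)$ translates $A''$ by the vector $\Log t$ defined by $\alpha(\Log t)=\log|\alpha(t)|$. Hence the two homomorphisms
\[
g\mapsto\tau_g(\lambda_{B''}),\qquad g\mapsto\log|\det(g\mid\fu_J(B''))|,
\]
defined on the stabilizer of $B''$ in $\Aut(G)(E)$, agree on $B''(E)$. This subgroup has finite index because $G$ is adjoint. So they agree at $\gamma$.
\end{proof}

\subsection{General position}

\begin{lemma}\label{l:general}
Let $Z\subset\sB$ be closed and irreducible. For all $B'\in\sB$ and $\mu,\lambda\in\fa^+$,
\[
\max_{B''\in Z}\ \langle\mu_{B'},\lambda_{B''}\rangle\ \ge\ \max_{y\in\supp Z}\ (w_0\mu,y\lambda).
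\]
There is a dense open subset $\Omega_Z\subset\sB$ such that equality holds for all $B'\in\Omega_Z$ and all $\mu,\lambda\in\fa^+$.
\end{lemma}

\begin{proof}
We use two standard facts. First, $(\mu,v\lambda)\ge(\mu,w\lambda)$ if $v\le w$ in the Bruhat order. Second, the bases $[S_y]$ and $[S_{w_0y}]$ are dual under the intersection pairing. Write $B'=gBg^{-1}$. Then $gS_w$ is the set of $B''$ such that $(B',B'')$ has position $\le w$.

Let $y\in\supp Z$. Then $[S_{w_0y}]\cdot[Z]\neq0$, so $gS_{w_0y}$ contains some $B''\in Z$. By \eqref{eq:position},
\[
\langle\mu_{B'},\lambda_{B''}\rangle\ge(\mu,w_0y\lambda)=(w_0\mu,y\lambda).
\]

By Kleiman's theorem \cite{Kle74}, in any characteristic there is a dense open set $\Omega_Z$ of $B'$ for which every $gS_w\cap Z$ is empty or of the expected dimension. Let $B'\in\Omega_Z$ and $B''\in Z$, and let $w$ be the position of $(B',B'')$. The intersection $gS_w\cap Z$ is proper and non-empty, so $[S_w]\cdot[Z]$ is a nonzero effective class. Hence $[S_w]\cdot[S_y]\ne0$ for some $y\in\supp Z$.

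The projective $T$-variety $w_0S_w\cap S_y$ is then non-empty, and so it has a $T$-fixed point. This gives $v\in W$ with $v\le y$ and $w_0v\le w$. Thus $w_0y\le w_0v\le w$, and
\[
\langle\mu_{B'},\lambda_{B''}\rangle=(\mu,w\lambda)\le(w_0\mu,y\lambda).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{s:proof}
For $B''\in\sB^\gamma$, write $\eta_J(B'')=(\rho_J)_{B''}$. This vector is $\gamma$-fixed, and its parabolic subgroup is $Q_J(B'')$.

\textbf{Step 1: necessity.} Let $\mu\in D(\gamma)$. Then $\gamma x=x+\xi$ for some $x\in X_F$ and some $\xi=\mu_{B'}\in\sC(X_F)$. The same equation holds in every $X_E$, so $\xi$ is admissible in every $X_E$.

Let $Z\subset\sB^\gamma$ be closed and irreducible, and let $y\in\supp Z$. By Lemmas \ref{l:general} and \ref{l:tau}, there is $B''\in Z$ with
\[
(w_0\mu,y\rho_J)\le\langle\xi,\eta_J(B'')\rangle\le\ell_J(Z).
\]
Thus $\mu\in\Delta(\gamma)$. If $F$ is archimedean, then $\xi$ is strongly admissible in $X_\C$, by the first part of the proof of Proposition \ref{p:symmetric}. So the second inequality is strict when $Z\subset\sB^\gamma_J$, and $\mu\in\Delta^\circ(\gamma)$.

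\textbf{Step 2: sufficiency for buildings.} Since $F$ is infinite and $G$ is connected reductive, $G(F)$ is Zariski dense in $G$ \cite[18.3]{Bor91}. Choose $g\in G(F)$ such that $B'=gBg^{-1}$ lies in $\Omega_Z$ for every component $Z$ of $\sB^\gamma$ and of each $\sB_J^\gamma$.

Let $\mu\in\Delta(\gamma)\cap\fa_F$, and put $\xi=\mu_{B'}=g\mu\in\sC(X_F)$. Lemma \ref{l:general} gives
\begin{equation}\label{eq:allJ}
\langle\xi,\eta_J(B'')\rangle\le\ell_J(B'')\qquad\text{for all $J$ and all }B''\in\sB^\gamma.
\end{equation}
Let $\eta\in\sC(X_F)$ be $\gamma$-fixed, and write $\eta=\lambda_{B''}$ with $\lambda=\sum c_J\rho_J$ as in Lemma \ref{l:tau}. By that lemma and \eqref{eq:position},
\begin{equation}\label{eq:sum}
\tau_\gamma(\eta)-\langle\xi,\eta\rangle=\sum_Jc_J\big(\ell_J(B'')-\langle\xi,\eta_J(B'')\rangle\big)\ge0.
\end{equation}
So $\xi$ is admissible in $X_F$. This holds for every $F$. If $F$ is non-archimedean, Proposition \ref{p:building} now gives $\mu\in D(\gamma)$.

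\textbf{Step 3: sufficiency for symmetric spaces.} Let $F$ be archimedean and $\mu\in\Delta^\circ(\gamma)\cap\fa_F$. Keep the notation of Step 2. By Lemma \ref{l:general}, the inequality \eqref{eq:allJ} is strict for $B''\in\sB^\gamma_J$.

Suppose that $\eta$ is tight. By \eqref{eq:sum}, we have $B''\notin\sB^\gamma_J$ whenever $c_J>0$. For these $J$, the vector $\eta_J(B'')$ has a $\gamma$-fixed representative $h_J\in\fg(\C)$. Write $B''=g'Bg'^{-1}$ with $g'\in G(\C)$. By \eqref{eq:reps},
\[
h_J\in\Ad(g')\rho_J+\fu_J(B''),
\]
and $\fu_J(B'')\subset\fu_\eta(\C)$ because $c_J>0$. Hence $h=\sum_{c_J>0}c_Jh_J$ lies in $\Ad(g')\lambda+\fu_\eta(\C)$. It is thus a $\gamma$-fixed representative of $\eta$ over $\C$.

If $F=\R$, then $h\in h_0+\fu_\eta(\C)$ for a real representative $h_0$ of $\eta$. Since $\gamma$ and $\fu_\eta$ are defined over $\R$, the real part of $h$ is a $\gamma$-fixed representative over $\R$. So $\xi$ is strongly admissible in $X_F$, and $\mu\in D(\gamma)$ by Proposition \ref{p:symmetric}.

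\textbf{Step 4: the closure.} Let $F$ be archimedean and $\mu\in\Delta(\gamma)\cap\fa_F$. By \eqref{eq:allJ} and Lemma \ref{l:general}, the weak inequalities \eqref{eq:main} also hold for the components of $\sB_J^\gamma$. The set $\Delta^\circ(\gamma)\cap\fa_F=D(\gamma)$ is non-empty; let $\mu'$ be a point of it. Then $(1-t)\mu+t\mu'\in\Delta^\circ(\gamma)\cap\fa_F$ for $0<t\le1$. Hence $\mu\in\overline{D(\gamma)}$. \qed

\section{Linearization of conjugacy classes}\label{s:linear}

In this section we prove Theorem \ref{thm:B}. Put $\gamma_t=\exp(tY)$ and $\gamma=\gamma_1$. Let $Y(x)\in T_xX$ be the initial velocity of $t\mapsto\gamma_tx$. If $\vartheta_x$ is the Cartan involution at $x$, then $T_xX$ is identified with its $(-1)$-eigenspace, and $Y(x)=\frac12(Y-\vartheta_xY)$. Hence $L(Y)$ is the set of types of the vectors $\xi$ such that $Y(x)=\xi_x$ for some $x$.

\begin{lemma}\label{l:flow}
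Let $s=1$, or let $s>0$ be sufficiently small. A vector $\eta$ fixed by $\gamma_s$ is fixed by all $\gamma_t$. For such $\eta$, we have $\tau_{\gamma_t}(\eta)=t\,\tau_\gamma(\eta)$, and $(Y(x),\eta_x)=\tau_\gamma(\eta)$ for all $x\in X$.
\end{lemma}

\begin{proof}
Let $Y=Y_{\rm ss}+Y_{\rm n}$ be the Jordan decomposition. If $\gamma_s\in P_\eta$, then its semisimple and unipotent parts lie in $P_\eta$. So $Y_{\rm n}\in\Lie P_\eta$, and $\exp(sY_{\rm ss})$ lies in a maximal torus $T'$ of $P_\eta$. Since $\ad(sY)$ has no nonzero eigenvalue in $2\pi i\Z$, the elements $\exp(sY_{\rm ss})$ and $Y_{\rm ss}$ have the same centralizer in $\fg$. Thus $Y_{\rm ss}$ centralizes $\Lie T'$, and so belongs to it. Hence $Y\in\Lie P_\eta$.

The continuous homomorphism $t\mapsto\tau_{\gamma_t}(\eta)=b_\eta(x,\gamma_tx)$ is linear. Differentiating it at $t=0$ gives the last formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (first part: $L(Y)\subset D(\gamma)$)]
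Suppose that $Y(x)=\xi_x$, and let $\eta$ be $\gamma$-fixed. By Lemmas \ref{l:flow} and \ref{l:busemann}(2),
\[
\tau_\gamma(\eta)=(\xi_x,\eta_x)\ge\langle\xi,\eta\rangle.
\]
If equality holds, then $\xi_x$ commutes with the representative $h=\eta_x$ of $\eta$. As $Y\in\Lie P_\eta$, we can write $Y=Y_0+Y_+$ with $[h,Y_0]=0$ and $Y_+\in\fu_\eta$. Since $\vartheta_xh=-h$, the component of $2\xi_x=Y-\vartheta_xY$ in the positive eigenspaces of $\ad h$ is $Y_+$. Therefore $Y_+=0$, and $\gamma$ fixes $h$. So $\xi$ is strongly admissible, and Proposition \ref{p:symmetric} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (second part: $D(\gamma)\subset L(Y)$)]
Let $\mu\in D(\gamma)$. Proposition \ref{p:symmetric} and Lemma \ref{l:JH} give a $\gamma$-fixed element $h$ and a vector $(\xi_0,\xi_1)$ of type $\mu$. By the hypothesis on $Y$, we have $\ker(\Ad\gamma-1)=\ker\ad Y$, so $Y\in\fm(F)$. Thus the $\gamma_t$ act on $X_0\times V$, and they act on $V$ as the translations by $tv$, for some $v\in V$. Admissibility of $\xi_1$ says that $(\xi_1,\zeta)\le(v,\zeta)$ for all $\zeta\in V$, so $\xi_1=v$. It remains to solve $Y(x)=(\xi_0)_x$ in $X_0$, where $Y(x)$ now denotes the induced vector field on $X_0$.

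By Lemma \ref{l:flow}, the vector $t\xi_0$ is stable for $\gamma_t$ when $t>0$ is small. By Proposition \ref{p:fixed}(3), there are $t_n\to0$ and $x_n\in X_0$ with
\[
\gamma_{t_n}x_n=x_n+t_n\xi_0.
\]
We may assume that $x_n$ converges in $X_0\cup\partial X_0$. If the limit is a point $x\in X_0$, take the difference of the two sides in a chart and divide by $t_n$. In the limit we obtain $Y(x)=(\xi_0)_x$, as required.

Suppose instead that the limit is a unit vector $\eta$ at infinity. Choose positive integers $m_n$ with $m_nt_n\to1$. Then $d(\gamma_{m_nt_n}x_n,x_n)\le m_nt_n|\xi_0|$ is bounded. The action on $X_0\cup\partial X_0$ is continuous, so $\gamma\eta=\eta$.

Choose $y$ in an apartment of $X_0$ whose cone contains $\xi_0$ and $\eta$. The $1$-Lipschitz map $\Phi_n(z)=\gamma_{t_n}^{-1}(z+t_n\xi_0)$ fixes $x_n$, so $d(\Phi_ny,x_n)\le d(y,x_n)$. By convexity of $d(\cdot,x_n)$, the tangent vector $\exp_y^{-1}(\Phi_ny)$ has non-negative inner product with the unit vector at $y$ pointing to $x_n$. Dividing by $t_n$ and passing to the limit gives
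\[
0\le\big((\xi_0)_y-Y(y),\ \eta_y\big)=\langle\xi_0,\eta\rangle-\tau_\gamma(\eta).
\]
This contradicts the stability of $\xi_0$.
\end{proof}

\section{Generalized affine Springer fibers of arbitrary elements}\label{s:KV}

We use the notation of Theorem \ref{thm:C}. Identify the standard apartment with $\fa$, so that $G(\mathcal O_F)$ is the stabilizer of the origin and $t^\mu$ is the translation by $\mu$. The kernel of $\kappa$ preserves the types of vertices, and $K_v$ is the stabilizer of $v$ in $\ker\kappa$. The passage from a point to a vertex below follows the saturation argument of \cite{KLM3}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
(1)$\Rightarrow$(2). By Theorem \ref{thm:A}, there is $x\in X_F$ with $\vd(x,\gamma x)=\mu$. After conjugating $\gamma$ in $G(F)$, we may assume that $x\in\fa$ and $\gamma x=x+\mu$. Then $p=t^{-\mu}\gamma$ fixes $x$, and $\kappa(p)=0$. So $p$ preserves the facet of $x$ and fixes each of its vertices $v$. Thus $\gamma\in t^\mu K_v$.

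(2)$\Rightarrow$(3). For each simple factor, the nonzero vertices of the fundamental alcove are the fundamental coweights divided by the coefficients of the highest root. Since $G$ is adjoint, all vertices of $\fa$ lie in $k_G^{-1}X_*(T)$. Hence $v=\Log a$ for some $a\in T(E)$. If $\gamma=t^\mu p$ with $p\in K_v$, then $a^{-1}pa$ fixes the origin of $X_E$. Therefore $a^{-1}\gamma a\in t^\mu G(\mathcal O_E)$.

(3)$\Rightarrow$(4) is clear. For (4)$\Rightarrow$(1), apply Theorem \ref{thm:A} over $E$, noting that $\Delta(\gamma)$ does not change with the base field.
\end{proof}

\begin{remark}\label{r:hyperspecial}
Let the residue field be finite and large, and let $v$ be a vertex that is not hyperspecial. Take $\gamma\in K_v$ whose image in the reductive quotient lies in no proper rational parabolic subgroup. Then $v$ is the only fixed point of $\gamma$. So the conditions of Theorem \ref{thm:C} hold for $\mu=0$, while \eqref{eq:KV} is empty.
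\end{remark}

\section{Springer correspondence and Langlands duality}\label{s:dual}

In this section, $F$ has characteristic zero and $\gamma\in G(F)$.

\subsection{A formula in terms of the Weyl group}
For a character $\chi$ of $T$, let $\mathcal L_\chi$ be the line bundle on $\sB$ induced by $-\chi$. For a cycle $Z$ of dimension $d$, the formula
\[
p_Z(\chi)=\int_Zc_1(\mathcal L_\chi)^d
\]
defines a homogeneous polynomial on $X^*(T)\otimes\R=\fa$. It determines the class of $Z$, because the rational cohomology of $\sB$ is generated in degree two. In particular, the polynomials $p_y:=p_{S_y}$ are linearly independent. For a subspace $\sE$ of their span, let $\supp\sE$ be the set of $y$ such that $p_y$ occurs in some element of $\sE$.

By \cite{BGG73}, for a reduced expression $y=s_{i_1}\cdots s_{i_d}$ we have
\begin{equation}\label{eq:BGG}
p_y(\chi)=\partial_{i_1}\cdots\partial_{i_d}(\chi^d),\qquad \partial_if=\frac{f-s_if}{\alpha_i}.
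\end{equation}

Let $\gamma=su$ be the Jordan decomposition. After conjugating over $\bar F$, we may assume that $s\in T$ and that $\nu=\nu(\gamma):=\Log s$ is dominant. Let $H$ be the connected centralizer of $s$, with flag variety $\sB_H$ and Weyl group $W_s$. Then $W_s$ is contained in the stabilizer $W_\nu$ of $\nu$. All components $Z$ of $\sB_H^u$ have the same dimension $d$. Let $\sE_0$ be the span of their polynomials $p_Z$, formed in $\sB_H$. We use the following two results.

\begin{itemize}
\item The space $\sE_0$ is an irreducible $W_s$-module, namely the Springer representation of $u$ with trivial local system. It occurs once in the polynomials of degree $d$, and not in lower degree \cite{HS77,BM81}.
\item Consequently, the $W_\nu$-module generated by $\sE_0$ is irreducible. It again occurs once in the polynomials of degree $d$, and not in lower degree. This is the truncated induction of Macdonald, Lusztig and Spaltenstein \cite[11.2.1]{Car85}.
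\end{itemize}

We denote the isomorphism class of this $W_\nu$-module by $\sigma=\sigma(\gamma)$, and the module itself by $\sE_\sigma$. Thus $\sE_\sigma$ is determined by $\sigma$, as its unique copy of lowest degree. When $\nu=0$, the representation $\sigma$ labels the stratum of $\gamma$ in the sense of Lusztig \cite{Lus15}.

\begin{theorem}\label{thm:weyl}
The polyhedron $\Delta(\gamma)$ consists of the $\mu\in\fa^+$ such that
\begin{equation}\label{eq:weyl}
(w_0\mu,y\lambda)\le(\nu,v\lambda)\qquad\text{for all }\lambda\in\fa^+,\ v\in W,\ y\in\supp(v^{-1}\sE_\sigma).
\end{equation}
It depends only on $(W,\fa,\fa^+)$, $\nu$ and $\sigma$.
\end{theorem}

\begin{proof}
The fixed locus $\sB^s$ is the disjoint union of the $H$-orbits of the points $vBv^{-1}$. Here $v$ runs over the representatives of $W_s\backslash W$ with $vBv^{-1}\cap H=B\cap H$. Let $i_v:\sB_H\to\sB$ be the embedding onto the orbit of $vBv^{-1}$. The components of $\sB^\gamma$ are the varieties $i_v(Z)$, where $Z$ is a component of $\sB_H^u$. Since $i_v^*\mathcal L_\chi$ is the line bundle on $\sB_H$ attached to $v\chi$, and $u$ is unipotent, we have
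\[
p_{i_v(Z)}=v^{-1}p_Z,\qquad \ell_J(i_v(Z))=(\nu,v\rho_J).
\]
Now $\theta=1$, so the $\rho_J$ generate $\fa^+$. Hence $\Delta(\gamma)$ is defined by \eqref{eq:weyl}, with $\sE_0$ in place of $\sE_\sigma$ and with $v$ restricted to the chosen representatives.

The group $W_s$ preserves $\sE_0$ and $\nu$, so we may let $v$ run over all of $W$. Moreover,
\[
\supp(v^{-1}\sE_\sigma)=\bigcup_{w\in W_\nu}\supp\big((wv)^{-1}\sE_0\big),
\]
and $(\nu,wv\lambda)=(\nu,v\lambda)$ for $w\in W_\nu$. So replacing $\sE_0$ by $\sE_\sigma$ gives the same system of inequalities.

Two root systems with the same $(W,\fa,\fa^+)$ differ by positive rescalings of the roots. Their inner products differ by a positive scalar on each irreducible factor. By \eqref{eq:BGG}, these changes multiply each $p_y$ by a positive constant, so they do not affect supports. For $\lambda$ a fundamental coweight, they multiply both sides of \eqref{eq:weyl} by the same positive constant. This proves the last assertion.
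\end{proof}

Together with Theorem \ref{thm:A}, this proves Theorem \ref{thm:D}. If $\gamma$ is regular, then $d=0$, and \eqref{eq:weyl} says that $\nu$ lies in the convex hull of $W\mu$. This is the condition of Weyl, Kostant and Mazur.

\subsection{An example in types B and C}\label{s:example}
We verify Example \ref{ex:intro}. Let $W$ be the group of signed permutations of the coordinates $x_1,x_2,x_3$. Its simple reflections are $s_1=(12)$, $s_2=(23)$ and the sign change $s_3$ of $x_3$. We have $w_0=-1$ and $\nu=ce_1$. Put $\omega_m=e_1+\dots+e_m$. The five elements $y=s_is_j$ of length two give the following table, in which $q_{ij}$ is a positive multiple of $p_y$.
\[
\begin{array}{c|c|c|c|c}
y&q_{ij}&(\mu,y\omega_1)&(\mu,y\omega_2)&(\mu,y\omega_3)\\ \hline
s_1s_2&(x_2-x_3)(2x_1-x_2-x_3)&\mu_2&\mu_2+\mu_3&\mu_1+\mu_2+\mu_3\\
s_2s_1&(x_1-x_2)(x_1+x_2-2x_3)&\mu_3&\mu_1+\mu_3&\mu_1+\mu_2+\mu_3\\
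s_1s_3&(x_1-x_2)x_3&\mu_2&\mu_1+\mu_2&\mu_1+\mu_2-\mu_3\\
s_2s_3&x_2x_3&\mu_1&\mu_1+\mu_3&\mu_1-\mu_2+\mu_3\\
s_3s_2&x_2^2-x_3^2&\mu_1&\mu_1-\mu_3&\mu_1+\mu_2-\mu_3
\end{array}
\]
The entries in the last three columns are non-negative on $\fa^+$. So the inequalities \eqref{eq:weyl} with $v^{-1}\nu=\pm ce_k$ reduce to $(\mu,y\omega_m)\ge c$ for $m\ge k$.

\textbf{Case I.} Let $\gamma_0$ be a transvection. Its Springer fiber in $\Sp_4$ consists of the flags whose Lagrangian contains the image of $\gamma_0-1$. This is the Schubert variety of $s_3s_2$, so $\sE_\sigma$ is spanned by $x_2^2-x_3^2$. Its translates for $k=1,2,3$ are spanned by
\[
x_2^2-x_3^2=q_{32},\qquad x_1^2-x_3^2=q_{21}+2q_{13}+q_{32},\qquad x_1^2-x_2^2=q_{21}+2q_{13}.
\]
By the table, one of the resulting inequalities is $\mu_1-\mu_3\ge c$, and it implies the others. For the element of $\SO_7$ in Example \ref{ex:intro}, we have $H=\GL_1\times\SO_4$ and $u=1$. The polynomial of $\sB_H$ is a multiple of $(x_2-x_3)(x_2+x_3)$, so the polyhedron is the same.

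\textbf{Case II.} Let $\gamma_0=I_2\oplus(-I_2)$. The centralizer of $\gamma$ in $\Sp_6$ is $\GL_1\times\Sp_2\times\Sp_2$, so $\sE_\sigma$ is spanned by $x_2x_3$. Its translates for $k=1,2,3$ are spanned by
\[
x_2x_3=q_{23},\qquad x_1x_3=q_{13}+q_{23},\qquad x_1x_2=\tfrac12q_{12}+\tfrac12q_{32}+q_{13}+q_{23}.
\]
One of the resulting inequalities is $\mu_1-\mu_2+\mu_3\ge c$, and it implies the others. It excludes $\mu=(c,c,0)$. On the other hand, the matrix
\[
\begin{pmatrix}e^c&0\\0&e^{-c}\end{pmatrix}\oplus\begin{pmatrix}0&e^c\\e^{-c}&0\end{pmatrix}\oplus\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
is conjugate to $\gamma$ in $\GL_6(\C)$ and has singular values $e^c,e^c,1,1,e^{-c},e^{-c}$.

\end{document}
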